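\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rk}{Remark}
\newtheorem{rks}[rk]{Remarks}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\G}{\mathbb{G}_{\mathrm m}}
\renewcommand{\L}{\mathbb{L}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\DM}{\mathbf{DM}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
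\newcommand{\ret}{\operatorname{ret}}
\newcommand{\prim}{{\operatorname{prim}}}
\newcommand{\sgn}{{\operatorname{sgn}}}
\numberwithin{equation}{section}

\begin{document}
\title{Determinants and finite dimensionality of motives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
Let $X$ be a smooth projective variety and let $h(X)$ be its Chow motive with rational coefficients. Two conjectures govern the zeta function
\[Z(X,T)=\sum_{i\ge 0}[S^i(h(X))]T^i.\]
The first, due to Kimura and O'Sullivan, says that $h(X)$ is finite-dimensional \cite{kim,akos}. It makes $Z(X,T)$ rational \cite[13.3]{andre}, and Kahn showed that it also gives a functional equation, whose constant is an invertible motive $\det h(X)$ \cite[Th. 1]{kahn}. The second, due to Kahn, identifies this constant: any invertible motive should be a Tate twist of an Artin motive of order at most $2$ (ibid., Conj. 2).

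For a hypersurface, $\det h(X)$ exists unconditionally modulo homological equivalence, and Kahn's conjecture then asks that one Hodge class on a power of $X$ be algebraic. Finite dimensionality, on the other hand, asks that a cycle be rationally equivalent to $0$. We prove in Theorem \ref{t1} that, for the class of smooth complex hypersurfaces, \emph{the two statements are equivalent}. They are also equivalent to the Hodge conjecture for the powers of very general hypersurfaces. Thus Kahn's conjecture, even modulo homological equivalence, supplies the hypothesis of his functional equation for all hypersurfaces. It also implies that all motives in characteristic $0$ are Schur-finite (Corollary \ref{c1}).

The determinant class is a well-known test for the Hodge conjecture (compare \cite{voisinH}). For K3 surfaces, the case singled out in \cite{kahn}, its algebraicity is covered by the recent preprint \cite{oai}. For a very general hypersurface of even dimension, invariant theory gives the Hodge conjecture only for the powers which are too small to contain this class; see for instance \cite[Lemma 6.10]{bbu}. Ayoub deduced the Schur finiteness of motives from a conjecture on the conservativity of nearby cycles \cite{ayoubC}, and Bondarko deduced the rationality of zeta functions from the conservativity of realisations \cite{bon2}. These hypotheses already concern rational equivalence. The closest precedent for our theorem is the work of Voisin \cite{voisin}, who passes from conjectures on cohomology classes to the vanishing of Chow groups of complete intersections by spreading cycles over the universal family.

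We borrow this method, in the form used for higher powers in \cite{flv}, as well as Ayoub's use of nearby cycles. Spreading controls about $D$ factors of a hypersurface of degree $D$, far fewer than Kimura's relation involves. We apply it to partial traces of the determinant cycle, for $D$ very large. We then degenerate so that a given motive $\Phi$, independent of $D$, splits off the limit. The main point is that a reductive group containing the monodromy of this degeneration must contain a very large special orthogonal group (Section \ref{s5}). This forces an exterior power of $\Phi$ to vanish. The converse uses a Thom--Sebastiani construction.

We do not prove the equivalent statements themselves. Nor do we obtain finite dimensionality for arbitrary varieties.

\section{The determinant of a hypersurface}
As in \cite{kahn}, an object of a $\Q$-linear pseudo-abelian tensor category is \emph{positive} (resp. \emph{negative}) if one of its exterior (resp. symmetric) powers vanishes. It is \emph{finite-dimensional} if it is the sum of a positive and a negative object. We write $\L$ for the Lefschetz motive.

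Let $X\subset\P^{n+1}$ be a smooth hypersurface of degree $D$ and dimension $n\ge1$, with hyperplane class $\eta$. The projector $\Delta_X-\frac1D\sum_i\eta^i\times\eta^{n-i}$ defines a motive $p(X)$ such that
\[h(X)=\1\oplus\L\oplus\dots\oplus\L^n\oplus p(X).\]
The cohomology of $p(X)$ is $H^n_\prim(X)$; let $b$ be its dimension. Modulo homological equivalence, the determinant of $p(X)$ is $\Lambda^bp(X)$ if $n$ is even and $(S^bp(X))^{-1}$ if $n$ is odd.

\begin{defn}
The \emph{determinant class} of a complex hypersurface $X$ is a generator of the line $\Lambda^bH^n_\prim(X,\Q)\subset H^{nb}(X^b,\Q)$.
\end{defn}

This is a Hodge class with nonzero self-intersection. It is algebraic if and only if $\det h(X)$ is a power of $\L$ modulo homological equivalence. For $n$ odd this always holds: take the power $b/2$ of the symplectic tensor given by the diagonal.

\begin{thm}\label{t1}
The following statements are equivalent.
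\begin{enumerate}
\item For every smooth complex hypersurface $X$, $\det h(X)$ is a power of $\L$ modulo homological equivalence.
\item The Hodge conjecture holds for all powers of a very general complex hypersurface of any dimension and degree.
\item The Chow motive of every smooth complex hypersurface is finite-dimensional.
\end{enumerate}
\end{thm}

The equivalence of (1) and (2) is classical. If the determinant class is algebraic on a very general hypersurface, it is algebraic on all of them by specialisation. Conversely, apart from quadrics and cubic surfaces, whose cohomology is algebraic, the monodromy on $H^n_\prim$ is Zariski dense in the orthogonal or symplectic group \cite{beau}. Hodge tensors on a very general $X$ are therefore invariant under $SO$ or $Sp$. These invariants are generated by the bilinear form and the determinant.

We prove (1) $\Rightarrow$ (3) in Sections \ref{s3}--\ref{s6}, and (3) $\Rightarrow$ (1) in Section \ref{s7}.

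\section{Mixed motives}
For a scheme $S$ over $\C$, let $\DM(S)$ be the category of constructible \'etale motives over $S$ with coefficients in $\bar\Q$, with its six operations \cite{ayoub6}. Extending the coefficients or the base field is faithful, so it does not affect finite dimensionality. For $a:Y\to S$ we put $h(Y/S)=a_*\1$ and $h_c(Y/S)=a_!\1$. Chow motives over a field form a full subcategory, with $\L=\1(-1)[-2]$. A motive is \emph{constant} if it comes from $\DM(\C)$, and \emph{mixed Tate} if it lies in the thick subcategory generated by the $\1(i)$. A \emph{Kummer motive} on a torus is a rank one summand of the direct image of $\1$ by an isogeny. If it is nontrivial, its direct images to $\operatorname{Spec}\C$ vanish. We shall use the following facts.

\smallskip
(A) The nearby cycle functor $\Psi$ of a function $s$ commutes with smooth inverse images, proper direct images and the Betti realisation. One has $\Psi\1=\1$ where $s$ is smooth. For any morphism $a$ there are natural maps $a_!\Psi\to\Psi a_!$ and $\Psi a_*\to a_*\Psi$. For a field $k\supset\C$, $\Psi:\DM(k(s))\to\DM(k)$ is a tensor functor \cite[Ch. 3]{ayoub6}, \cite{ayoubB}.

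\smallskip
(B) The computation of $\Psi\1$ for normal crossings (\cite[3.3]{ayoub6}, \cite{ais}) has two consequences. First, let $s$ be a monomial on a toric variety which is smooth outside $s=0$. Then the fibre of $\Psi\1$ at a fixed point is mixed Tate. Indeed, on each orbit of a toric resolution, $\Psi\1$ is built from twists and shifts of Kummer motives. Secondly, the cone of $\1\to\Psi\1$ at a nondegenerate critical point is mixed Tate, since its semistable reduction only introduces quadrics.

\smallskip
(C) The weight complex functor $w$, from $\DM(\C)$ to the homotopy category of bounded complexes of Chow motives, is a conservative tensor functor which is the identity on Chow motives \cite{bon,aoki}. If $Q$ is mixed Tate, $w(Q)$ is a sum of shifted powers of $\L$. Its realisation is the associated graded of the Betti realisation of $Q$, by the degeneration of the weight spectral sequence. Hence a morphism $f$ of mixed Tate motives with zero Betti realisation has $w(f)=0$. Also, a Chow motive which is mixed Tate is a sum of powers of $\L$.

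\begin{lemma}\label{l1}
Let $\T$ be the torus with coordinates $t_1,\dots,t_e$ and let $E=\C((t_1))\cdots((t_e))$. For $Q,Q'\in\DM(\C)$, there are linear retractions
\[\ret:\Hom(Q_E,Q'_E)\to\Hom(Q,Q')\]
with the following properties.\\
a) They commute with composition and tensor product with constant morphisms, hence with partial traces.\\
b) Let $V\in\DM(\T)$ be mixed Tate, with realisation a shift of a local system $\mathbb V$. Assume that the pairing of $H^0(\T,\mathbb V)$ with $H^0(\T,\mathbb V^*)$ is zero. For $\alpha:\1\to Q_E\otimes V_E$ and $\beta:\1\to Q'_E\otimes V_E^*$, let $\langle\alpha,\beta\rangle:\1\to(Q\otimes Q')_E$ be their contraction. Then $w(\ret\langle\alpha,\beta\rangle)=0$.
\end{lemma}

\begin{proof}
For a field $k$, the closed and generic points $i,j$ of $\operatorname{Spec}k[[t]]$ give a lax monoidal functor $i^*j_*:\DM(k((t)))\to\DM(k)$. Composing $e$ of them, we get $\kappa:\DM(E)\to\DM(\C)$, with $\kappa(Q_E\otimes-)=Q\otimes\kappa(-)$. Let $a$ be the structure map of $\T$. By adjunction there is a natural map $a_*V\to\kappa(V_E)$, compatible with products. It is an isomorphism for $V=\1$, where both sides are $(\1\oplus\1(-1)[-1])^{\otimes e}$. So it is an isomorphism for all mixed Tate $V$. Restriction to $1\in\T$ now gives a retraction $\kappa(\1)\to\1$. We define $\ret(f)$ as the composite
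\[Q\to Q\otimes\kappa(\1)\xrightarrow{\kappa(f)}Q'\otimes\kappa(\1)\to Q'.\]
Then a) is clear. In b), $\ret\langle\alpha,\beta\rangle$ factors through $1_{Q\otimes Q'}\otimes f$, where
\[f:a_*V\otimes a_*V^*\to V_1\otimes V_1^*\to\1.\]
This is a morphism of mixed Tate motives with zero realisation, and we apply (C).
\end{proof}

\section{Partial traces}\label{s3}
From now on $n\ge2$ is even and $m=n+1$. For a hypersurface $X$ of dimension $n$ we set $M=p(X)\otimes\L^{-n/2}$. This motive is self-dual. We write $A_l$ for the antisymmetrising projector on an $l$-th tensor power.

\begin{prop}\label{p1}
Assume that the determinant class is algebraic for all smooth complex hypersurfaces of dimension $n$ and degree $D$. Let $X$ be such a hypersurface over an extension of $\C$. Then there are an Artin motive $\epsilon$ of square $\1$ and morphisms of Chow motives $\delta:\epsilon\to\Lambda^bM$, $\delta':\Lambda^bM\to\epsilon$ with the following property. For $l\le b$ and $2l\le D+1$, the partial trace of $\delta\delta'\in\End(M^{\otimes b})$ over the last $b-l$ factors is $\binom bl^{-1}A_l$.
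\end{prop}

\begin{proof}
Let $B$ be the space of equations of smooth hypersurfaces, and let $\epsilon$ be the Artin motive on $B$ given by the determinant of the monodromy. By spreading and specialising cycles, we may assume that $X$ is the generic hypersurface, over $K=\C(B)$. Since $\bar K\simeq\C$, the determinant class is algebraic over a finite Galois extension of $K$. Averaging against $\epsilon$, we get a homologically nontrivial $\delta$. Let $\delta'$ be the multiple of its transpose such that $\delta'\delta=1$. The partial trace in question is an endomorphism of $\Lambda^lM$ over $K$, of trace $1$. So it is enough to show that $\End_K(\Lambda^lM)$ consists of scalars.

Stratify $(\P^m)^{2l}$ by partial diagonals. Any $D+1$ distinct points impose independent conditions on forms of degree $D$. Hence, over each stratum, the forms vanishing at the points make up a vector bundle. By homotopy invariance and localisation, $CH^*(X^{2l})_\Q$ is spanned by the direct images of monomials in the hyperplane classes under the partial diagonals.

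Such a cycle is attached to a partition of the $l$ source and $l$ target indices. If a block has one element, the primitive projectors kill the cycle. If a block has two source indices or two target indices, $A_l$ kills it. The remaining partitions give graphs of permutations, with no hyperplane class for dimension reasons. These act on $\Lambda^lM$ by $\pm1$.
\end{proof}

\section{A degeneration}\label{s4}
Fix pairwise coprime odd integers $a_1,\dots,a_n>1$, and put $a_m=2$. Fix a complex polynomial with smooth zero locus, of the form
\begin{equation}\label{eq1}
g=x_1^{a_1}+\dots+x_n^{a_n}+\sum_{\sum u_i/a_i<1}g_ux^u.
\end{equation}
Let $U\subset\A^m$ have equation $z^2=g$, where $z=x_m$. Denoting by a minus sign the anti-invariant part under $z\mapsto-z$, we have
\[h_c(U)=\L^n\oplus h_c(U)^-,\qquad\text{and we set}\quad\Phi=h_c(U)^-\otimes\L^{-n/2}.\]
We want to show that $\Phi$ is positive. A general translation preserves the form \eqref{eq1}. So we may assume that $g=0$ is transverse to all coordinate subspaces, and in particular that $g(0)\ne0$.

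Let $D=(m+1)\rho$, where $\rho$ is a large integer. \emph{Bounded} will mean bounded independently of $\rho$. Let
\[\Delta=\{u\in\R^m\mid u_i\ge0,\ \textstyle\sum u_i\le D\},\qquad\sA=\Delta\cap\Z^m.\]
Let $o=(\rho,\dots,\rho)$, let $P=\{u\mid u_i\ge-1,\ \sum u_i\le1\}$, and put $P_h=o+hP$. Thus $\Delta=P_\rho$. Every point of $\sA$ lies on $\partial P_h$ for an integer $h\in[0,\rho]$, which we call its \emph{layer}.

Choose a regular unimodular triangulation of $P$, restrict it to $\partial P$, and take the cones over its simplices, placed with apex at $o$. These cones are unimodular, because the facets of $P$ are at lattice distance $1$ from the origin. Order their rays. In each maximal cone, with coordinates $c_1,\dots,c_m$, cut along the hyperplanes $c_i+c_{i+1}+\dots+c_j\in\Z$. This standard construction gives a regular unimodular triangulation $\Sigma$ of $\Delta$ \cite[\S4]{hpps}. Its edges have bounded length. Each simplex lies in one of the cones, between two consecutive layers. In particular, \emph{a simplex not contained in $\partial\Delta$ has an interior vertex}.

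Let $\nu:\sA\to\Q$ be a general height function inducing $\Sigma$. Let $\Theta\subset\Delta$ be the simplex $\sum u_i/a_i\le1$. By coprimality, the only lattice points on its facet $\sum u_i/a_i=1$ are the $m$ vertices $v_1,\dots,v_m$. Define $\nu'$ to be $\nu$ outside $\Theta$. On $\Theta$, let it be the affine function which agrees with $\nu$ at the $v_i$ and has a very large value at $0$. Then $\nu'\ge\nu$. In the subdivision induced by $\nu'$, $\Theta$ is a cell. The cells not containing $0$ are simplices, and their vertices are their only marked points.

In the next formula we subtract an affine function from $\nu'$ and multiply by an integer, so that the associated convex function vanishes on $\Theta$ and is integral affine on each cell. Let $\T$ be the torus with coordinates $t_0$ and $t_v$, $v\in\sA\setminus\Theta$. Consider the family of hypersurfaces of degree $D$ in $\P^m$ with affine equation
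\begin{equation}\label{eq2}
g-t_0z^2+\sum_{v\in\sA\setminus\Theta}t_vs^{\nu'(v)}x^v=0.
\end{equation}
Let $\sS$ be the Kummer motive of $\sqrt{t_0}$.

\begin{prop}\label{p2}
The family \eqref{eq2} is smooth over a punctured neighbourhood of $\T\times\{s=0\}$. If $\sM$ is the corresponding family of motives $M$, then
\[\Psi\sM\simeq(\sS\otimes\Phi)\oplus\bigoplus_\lambda\sK_\lambda\otimes J_\lambda\otimes W_\lambda\quad\text{in }\DM(\T).\]
Here the sum is finite, $\sK_\lambda$ is a Kummer motive, $J_\lambda$ is constant and invertible, and $W_\lambda$ is mixed Tate.
\end{prop}

\begin{proof}
The function $\nu'$ defines a toric degeneration of $\P^m$ over the $s$-line. The orbits $O_\sigma$ of its special fibre correspond to the cells $\sigma$. Let $\sX\to\T\times\A^1$ be the closure of \eqref{eq2} in this degeneration.

The cell $\{0\}$ gives a chart $\A^m\times\A^1$. In it, $\sX$ is smooth over $\T\times\A^1$ along its special fibre $U_\T=\{t_0z^2=g\}$. If $0\notin\sigma$, then $\sX$ meets $O_\sigma\times\T$ in the hypersurface $Z_\sigma$ defined by the terms of \eqref{eq2} indexed by the vertices of $\sigma$. This is smooth over $\T$. Since the slopes are integral, the chart of $\sigma$ is a product $O_\sigma\times Y$, where $Y$ is toric with a fixed point and $s$ is a monomial on $Y$. The projection $\sX\to Y\times\T$ is smooth along $Z_\sigma$. The first assertion follows by properness. By (A) and (B), the nearby motive of the family is an iterated extension of
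\[h_c(U_\T/\T)=\L^n\oplus(\sS\otimes h_c(U)^-)\]
and of the $h_c(Z_\sigma/\T)$ tensored with constant mixed Tate motives.

Let $y_v$ be the term of index $v$ in the equation of $Z_\sigma$. The map $(y_v)$ is a translate of an isogeny from $O_\sigma$ to the torus of a projective space, and $Z_\sigma$ is the inverse image of the hyperplane $\sum y_v=0$. Therefore
\[h_c(Z_\sigma/\T)=\bigoplus_\lambda\sK_\lambda\otimes F_{\sigma,\lambda}.\]
Here $\lambda=(\lambda_v)$ runs through the families in $\Q/\Z$, indexed by the vertices of $\sigma$, with $\sum\lambda_v(v,1)=0$. The Kummer motive $\sK_\lambda$ is that of $t_0^{-\lambda_{v_m}}\prod_{v\notin\Theta}t_v^{-\lambda_v}$. The constant motive $F_{\sigma,\lambda}$ is the compactly supported motive of the hyperplane with coefficients in $\prod y_v^{\lambda_v}$.

For $\lambda=0$, $F_{\sigma,\lambda}$ is mixed Tate and we put $J_0=\1$. Suppose $\lambda\ne0$. If $\lambda_v=0$ and we allow $y_v$ to vanish, the hyperplane becomes a torus with nontrivial Kummer coefficients. Hence deleting $v$ from $\sigma$ only shifts $F_{\sigma,\lambda}$. If no $\lambda_v$ is zero, $F_{\sigma,\lambda}$ is a rank one eigenmotive $J_\lambda$ of a Fermat hypersurface. It is finite-dimensional by \cite{sk,kim}, hence invertible. So $F_{\sigma,\lambda}$ is always a shift of a motive $J_\lambda$ which depends only on $\lambda$, extended by zero to $\sA$.

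A family $\lambda$ supported on $v_1,\dots,v_m$ satisfies $a_i\lambda_{v_i}=0$ and $\sum\lambda_{v_i}=0$, so it is zero. It follows that the $\sK_\lambda$ are distinct from each other and from $\sS$. The thick subcategories generated by the constant multiples of distinct Kummer motives are mutually orthogonal. So the iterated extension splits according to the Kummer motives. Removing the powers of $\L$ and twisting, we get the statement.
\end{proof}

\section{The monodromy}\label{s5}
The Betti realisation of $\Psi\sM$ is an orthogonal local system on $\T$. Let $H$ be its complex fibre, of dimension $b$.

\begin{prop}\label{p3}
There is a bounded integer $c$ with the following property, for $\rho$ large. If $\Gamma\subset\pi_1(\T)$ has finite index and $c<j<b-c$, then $(\Lambda^jH)^\Gamma$ is totally isotropic.
\end{prop}

Call $v\in\sA$ \emph{far} if neither $v$ nor any of its neighbours in $\Sigma$ lies in $\Theta$. The other vertices are at bounded distance from $0$. We shall only use the loops of the variables $t_v$ with $v$ far.

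Let $\C[\Sigma]$ be the face ring of $\Sigma$. It has generators $\xi_v$, $v\in\sA$, and a monomial vanishes if its support is not a simplex. Let $R$ be its quotient by the elements $\theta_\ell=\sum\ell(v)\xi_v$, for $\ell$ an affine function. Then $R$ vanishes in degrees $>m$. Let $L\subset R$ be the ideal generated by the $\xi_v$ with $v$ interior. By the construction of $\Sigma$, it is also the image of the ideal of all simplices not contained in $\partial\Delta$.

\begin{lemma}\label{l2}
There is an isomorphism $H\simeq L$ under which, for every far $v$, a power of the monodromy of $t_v$ is the exponential of a nonzero multiple of $\xi_v$.
\end{lemma}

\begin{proof}
1. We first replace $\nu'$ by $\nu$. Let $E_\sA$ be the principal $\sA$-determinant, whose nonvanishing expresses the nondegeneracy of $\sum_\sA t_vx^v$. For a height function $\omega$, let $B_\omega\subset\C^\sA$ be the set where the $\omega$-initial form of $E_\sA$ does not vanish. The primitive cohomology of $\sum t_vs^{\omega(v)}x^v=0$, for $s>0$ small, gives a local system $H_\omega$ on $B_\omega$. Our local system is the restriction of $H_{\nu'}$ to $\T$.

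Let $\omega$ be on the segment $[\nu,\nu']$. It is obtained from $\nu$ by raising heights in $\Theta$. So the cells containing a far vertex are still the simplices of $\Sigma$ containing it. The initial form of $E_\sA$ is, up to a constant, a product of powers of the principal determinants of the maximal cells, and a simplex contributes a monomial \cite[Ch. 10, \S1]{gkz}. Thus $B_\omega$ is the product of the torus $\T'$ of far variables with a connected variety. Hence $H_\omega$ defines a representation of $\pi_1(\T')$, up to isomorphism. For $\omega'$ near $\omega$ on the segment, $H_{\omega'}$ is obtained from $H_\omega$ by the substitution $t_v\mapsto t_vs^{(\omega'-\omega)(v)}$, which does not affect the far variables. So this representation is constant along the segment.

2. For $H_\nu$, the result is essentially that of Stienstra \cite{sti}; we recall the argument. Identify $v$ with $(v,1)$. Let $S$ be the algebra with basis $[\mu]$, for $\mu$ a lattice point of the cone over $\Delta\times\{1\}$, and let $I$ be the ideal of interior points. Put
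\[D_\ell[\mu]=\ell(\mu)[\mu]+\sum_v\ell(v)t_v[\mu+v].\]
Let $Z$ be the intersection of the hypersurface with $\G^m$. By Batyrev's theorem \cite{bat} (see also \cite{sti}), $S/\sum D_\ell S$ is $H^m(\G^m,Z)$, with connection $\partial/\partial t_v+[v]$. The image of $I/\sum D_\ell I$ is its lowest weight part, which is $H^n_\prim$.

Write $t_v=\prod s_i^{\nu_i(v)}$, where the $\nu_i$ are integral height functions inducing $\Sigma$, which form a basis of $\Q^\sA$ and have $\nu$ as a positive combination. Each $\mu$ is uniquely $\sum c_vv$, with integers $c_v\ge0$ supported on a simplex. Replace the basis vector $[\mu]$ by $\prod t_v^{c_v}[\mu]$. By strict convexity, this extends $S$ and $I$ over $s=0$, with fibres $\C[\Sigma]$ and its ideal of interior simplices. The terms of highest degree of the $D_\ell$ become the $\theta_\ell$. A basis of these is a regular sequence on both fibres, with quotients of finite dimension, since $\Sigma$ is a ball \cite[Ch. II]{stanley}. So both quotients by the $D_\ell$ are free near $s=0$, and carry logarithmic connections.

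At $s=0$, the covariant derivative along $t_v\partial/\partial t_v$ becomes
\[\nabla_v=\xi_v\,\partial/\partial\xi_v+\xi_v,\]
and $D_\ell$ becomes $\sum\ell(v)\nabla_v$. The element $\prod\nabla_v^{c_v}(1)$ is $\prod\xi_v^{c_v}$ plus monomials of lower degree with the same support. This gives a linear automorphism of $\C[\Sigma]$ which preserves the interior ideal and conjugates each $\xi_v$ to $\nabla_v$. In particular the residues are nilpotent, so both extensions are Deligne's canonical extensions. As the canonical extension is an exact functor, that of $H^n_\prim$ has fibre $L$ and residues $\xi_v$. The lemma follows.
\end{proof}

\begin{lemma}\label{l3}
There is a bounded $c$ such that, for $\rho$ large, every direct sum decomposition of $L$ stable under the far $\xi_v$ has a summand of codimension $\le c$.
\end{lemma}

\begin{proof}
A graded module of finite dimension which is indecomposable as a graded module is indecomposable \cite{gg}. By the Krull--Schmidt theorem, it is therefore enough to treat graded decompositions.

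1. View $y\in L_1$ as a piecewise affine function on $\Delta$ vanishing on $\partial\Delta$. Call \emph{wall} a simplex of codimension $1$ not contained in $\partial\Delta$. We claim:
\begin{itemize}
\item[$(*)$] If $u$ is a vertex of a wall $\sigma$, if another vertex of $\sigma$ is interior, and if $\xi_uy=0$, then $y$ is affine across $\sigma$.
\end{itemize}
Indeed, $R$ maps to the cohomology of the smooth toric variety of the fan over $\Sigma$. The simplex $\sigma\setminus\{u\}$ defines a compact surface. The integral of $\xi_uy$ on it is the degree of $y$ on the curve of $\sigma$, which is the change of slope across $\sigma$. For $0<h<\rho$, $(*)$ has two consequences.
\begin{itemize}
\item[(a)] If $\xi_uy=0$ for all $u$ in layers $<h$, then $y$ is affine on $P_h$.
\item[(b)] If $\xi_uy=0$ for all $u$ in layers $>h$, then $y$ is affine on $\Delta\setminus P_h$, hence zero there.
\end{itemize}

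2. Let $q$ be a graded projector of $L$ commuting with the far $\xi_u$, and let $v$ be an interior vertex. We have $\xi_uq(\xi_v)=0$ when $u$ is far and outside the star of $v$. By $(*)$, $q(\xi_v)$ can change slope only at bounded distance from $0$ or $v$. For a suitable bounded $r_1$, the points at distance $>r_1$ from both can be joined by paths avoiding these walls. So $q(\xi_v)$ is affine on these points, hence zero on them, since it vanishes on $\partial\Delta$.

Choose a bounded $r_2$, much larger than $r_1$ and than the edges. For $|v|>r_2$ we may write
\[q(\xi_v)=y_v+z_v,\]
where $y_v$ and $z_v$ are supported within distance $r_1$ of $v$ and $0$ respectively. The vertices close to the support of $y_v$ are far and kill $z_v$. Hence
\begin{align}
\xi_uy_v&=0&&\text{for all $u$ outside the star of $v$,}\label{eq3}\\
\xi_uy_v&=\xi_vy_u&&\text{for adjacent interior $u,v$ with $|u|,|v|>r_2$.}\label{eq4}
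\end{align}
In \eqref{eq4}, both sides equal $q(\xi_u\xi_v)$.

By \eqref{eq3} and (b), $y_o=\alpha\xi_o$ for a scalar $\alpha$, and so $q(\xi_o^2)=\alpha\xi_o^2$. Moreover $\xi_o^2\ne0$ by $(*)$. This applies to all the projectors of the decomposition, so $\xi_o^2$ lies in one summand. We now take for $q$ the projector onto the sum of the others. Then $y_o=0$, and we must bound the rank of $q$.

3. Call an interior vertex \emph{good} if every edge path starting from it, with strictly decreasing layers, stays in $|u|>r_2$. Only a bounded number of outer layers meet $|u|\le r_2$. So all interior vertices beyond a bounded distance from $0$ are good. We show that $y_v=0$ for good $v$, by induction on the layer $h$ of $v$. We may assume $h>0$.

The neighbours of $v$ in layer $h-1$ are good. By induction, \eqref{eq3}, \eqref{eq4} and (a), $y_v$ is affine on $P_h$. If $h=\rho-1$, this gives $y_v=0$, as the support of $y_v$ has bounded diameter. Otherwise $y_v$ vanishes outside $P_{h+1}$, by (b). Choose a facet of $P$ whose cone does not contain $v-o$, and a lattice point $a$ in its relative interior. The vertices $u=o+ha$ and $u'=o+(h+1)a$ are adjacent, and are outside the star of $v$. By \eqref{eq3} and $(*)$, $y_v$ is affine on the star of $u$ and on that of $u'$. These stars share a maximal simplex. The first contains an open subset of $P_h$, and the second an open subset of $\Delta\setminus P_{h+1}$. So $y_v$ vanishes on $P_h$, and hence at every vertex.

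4. The space $L$ is spanned by monomials $\xi^e\xi_v$ of degree $\le m$, supported on a simplex, with $v$ interior. For all but a bounded number of them, $v$ is good and $q(\xi^e\xi_v)=\xi^ez_v$. This is zero if $e\ne0$, and lies in a fixed space of bounded dimension if $e=0$. Thus $q$ has bounded rank.
\end{proof}

The next lemma is in the spirit of the computations of Looijenga and Lunts \cite{ll}.

\begin{lemma}\label{l4}
For $\rho$ large, the Lie algebra $\fh$ of a reductive subgroup of $O(H)$ containing the image of $\Gamma$ contains $\mathfrak{so}(H')$, for some nondegenerate $H'\subset H$ of codimension $\le c$.
\end{lemma}

\begin{proof}
By Lemma \ref{l2}, $\fh$ contains the far $\xi_v$. They are nilpotent. Their ranks are at most a bounded number $r$, since $\xi_vR$ is spanned by monomials on the star of $v$. By Lemma \ref{l3}, $H$ has an irreducible $\fh$-submodule $H'$ of codimension $\le c$. As $b\to\infty$ with $\rho$, $H'$ is not totally isotropic, so it is nondegenerate.

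Write $H'=\bigotimes H_i$ according to the simple factors $\fh_i$ of $\fh$. If $\xi_v$ has a component acting nontrivially on $H_i$, then $r\ge\dim H'/\dim H_i$. Indeed, that component is a limit of conjugates of $\xi_v$. Since $\dim H'>r^2$, this happens for at most one index $i$, say $i=1$. Lemma \ref{l3} then shows that it does happen and that $H'=H_1$.

A long root vector of $\fh_1$ lies in the closure of every nonzero nilpotent orbit, so it has rank $\le r$ on $H'$. Under the corresponding $\mathfrak{sl}_2$, $H'$ has at most $r$ nontrivial summands, each of dimension $\le r+1$. Hence the Dynkin index
\[\frac{\dim H'}{\dim\fh_1}\Big((\varpi,\varpi)+\sum_{\alpha>0}(\varpi,\alpha)\Big)\]
is bounded. Here $\varpi$ is the highest weight and long roots have square $2$. Let $l$ be the rank of $\fh_1$. At least $l$ positive roots involve any given simple root, so the bracket is at least $l/3$. Therefore $\dim H'=O(l)$. For $\rho$ large, $l$ is then large and $\fh_1$ is classical. Moreover $H'$ is the standard representation or its dual, since the other nontrivial ones have dimension at least of the order of $l^2$. As $H'$ is orthogonal, $\fh_1=\mathfrak{so}(H')$. Finally $\fh_1$ acts trivially on $H'^\perp$, which has dimension $\le c$.
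\end{proof}

\begin{proof}[Proof of Proposition \ref{p3}]
Suppose that $\Gamma$ fixes a non-isotropic vector $x\in\Lambda^jH$. The closed $O(H)$-orbit in the closure of the orbit of $x$ is not $\{0\}$. Its stabilisers are reductive, and by Luna's slice theorem one of them contains the stabiliser of $x$ \cite{luna}. By Lemma \ref{l4}, some $\mathfrak{so}(H')$ fixes a nonzero vector in
\[\Lambda^jH=\bigoplus_i\Lambda^iH'\otimes\Lambda^{j-i}H'^\perp.\]
But $\Lambda^iH'$ has no invariants for $0<i<\dim H'$. So $j\le c$ or $j\ge b-c$.
\end{proof}

\section{Finite dimensionality}\label{s6}
In this section we assume that the determinant class is algebraic for all smooth complex hypersurfaces of dimension $n$, in infinitely many degrees divisible by $n+2$.

\begin{prop}\label{p4}
The motive $\Phi$ of Section \ref{s4} is positive. Hence so is $h_c(U)$.
\end{prop}

\begin{proof}
Put $k=c+1$, and take one of these degrees $D$, very large. Apply Proposition \ref{p1}, with $l=2k$, to the hypersurface \eqref{eq2} over $\C(\T)(s)$. Then apply the tensor functor $\Psi$. Replace the coordinates of $\T$ by suitable roots, and extend scalars to the field $E$ of Lemma \ref{l1}. The Kummer motives and $\Psi\epsilon$ become trivial. By Proposition \ref{p2}, $M$ becomes
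\[N=\Phi\oplus W,\qquad W=\bigoplus J_\lambda\otimes W_\lambda.\]
We get $\delta:\1\to\Lambda^bN$ and $\delta':\Lambda^bN\to\1$ such that the partial trace of $\delta\delta'$ over the last $b-2k$ factors is $\binom b{2k}^{-1}A_{2k}$.

Take the diagonal block of this identity on $\Phi^{\otimes k}\otimes W^{\otimes k}$, and then its partial trace over $W^{\otimes k}$. The right hand side becomes
\begin{equation}\label{eq5}
\binom b{2k}^{-1}\binom{2k}k^{-1}\binom{b-\chi(\Phi)}k\,A_k\in\End(\Phi^{\otimes k}),
\end{equation}
where $\chi(\Phi)$ is the Euler characteristic. The scalar is nonzero for $D$ large.

On the left hand side, expand each trace over $N$ as a trace over $\Phi$ plus a trace over $W$. In each term, some number $j$ of the $b$ factors are $W$, and $k\le j\le b-k$. Up to the order of the factors, the corresponding components of $\delta$ and $\delta'$ are morphisms
\[\1\to\Phi^{\otimes(b-j)}\otimes\Lambda^jW,\qquad\1\to(\Phi^*)^{\otimes(b-j)}\otimes(\Lambda^jW)^*.\]
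The term is their contraction over $\Lambda^jW$, followed by a partial trace over copies of $\Phi$.

Since the $J_\lambda$ are invertible, $\Lambda^jW$ is a sum of motives $J\otimes V$, with $J$ constant and invertible and $V$ mixed Tate on $\T$. The realisation of $V$ is a shift of a direct summand of the local system $\Lambda^jH$. As $c<j<b-c$, Proposition \ref{p3} shows that $V$ satisfies the hypothesis of Lemma \ref{l1} b). So $w\circ\ret$ kills every term. It therefore kills the constant morphism \eqref{eq5}. This means that $w(\Lambda^k\Phi)=0$, and $\Lambda^k\Phi=0$ by (C).
\end{proof}

\begin{lemma}\label{l5}
Let $g_0\in\C[x_1,\dots,x_n]$ be any polynomial with smooth zero locus, and let $V=\{z^2=g_0\}$. Then the canonical map $h_c(V)\to h(V)$ factors through a positive motive.
\end{lemma}

\begin{proof}
Choose all $a_i>\deg g_0$, $i\le n$. Let $a$ be the projection of the family $z^2=g_0+s\sum x_i^{a_i}$ to the $s$-line. Its total space is smooth, and $a$ is smooth along the special fibre $V$. The generic fibre is smooth. Over $\overline{\C(s)}\simeq\C$, it has the form considered in Section \ref{s4}, after rescaling the $x_i$. By Proposition \ref{p4} and (A), $\Psi a_!\1$ is positive. The canonical map is the composite
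\[h_c(V)=a_!\Psi\1\to\Psi a_!\1\to\Psi a_*\1\to a_*\Psi\1=h(V).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}, $(1)\Rightarrow(3)$]
Let $X\subset\P^{p-1}$ be defined by a form $F$ of degree $d$. If $p$ is even, put $\varphi=z^2-1$ and $n=p$. If $p$ is odd, put $\varphi=z^2-y^3-1$ and $n=p+1$. Let $C=\{\varphi=0\}$, in $\A^1$ or $\A^2$. Then $C^-:=h_c(C)^-$ is $\1$ or the $h^1$ of an elliptic curve. Let $V=\{F(x)=\varphi\}\subset\A^{n+1}$. Let $\mu_d$ act on the variables $x$, and consider the summand
\[N=h_c(V/\mu_d)^-\quad\text{of }h_c(V).\]

Give $x,y,z$ the weights $6,2d,3d$, and let $\bar V$ be the closure of $V$ in the weighted projective space with one more variable of weight $1$. It has quotient singularities, so $h(\bar V)$ is a Chow motive satisfying Poincar\'e duality. The automorphism $(x,y,z)\mapsto(e^{6\pi i/d}x,y,-z)$ acts trivially on $\bar V\setminus V$ and by $-1$ on $N$. Hence $N$ maps isomorphically onto the corresponding summand of $h(\bar V)$ and, by duality, onto that of $h(V)$. By Lemma \ref{l5}, $N$ is a positive Chow motive.

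Replace $\A^p/\mu_d$ by its resolution, the total space of $\mathcal O(-d)$ over $\P^{p-1}$, with fibre coordinate $\tau$. Then $V/\mu_d$ is replaced by $\tilde V=\{\tau F(x)=\varphi\}$, and $\{0\}\times C$ by $\P^{p-1}\times C$. Over $\P^{p-1}\setminus X$ we may solve for $\tau$, and this part contributes nothing to $h_c(\tilde V)^-$. The rest of $\tilde V$ is a line bundle over $X\times C$. We thus get an exact triangle
\[N\to(h(X)\otimes\L\otimes C^-)\oplus C^-\to h(\P^{p-1})\otimes C^-\xrightarrow{+1}.\]
It splits, because its terms are Chow motives. So $h(X)\otimes C^-$ is finite-dimensional. Since $C^-$ is finite-dimensional with $\chi(C^-)\ne0$, the summand $h(X)$ of $h(X)\otimes C^-\otimes(C^-)^*$ is finite-dimensional as well.
\end{proof}

\section{The converse}\label{s7}
For a nonsingular form $F$ of degree $d$ in $p$ variables, let
\[\phi(F)=H^p(\C^p,\{\operatorname{Re}F>0\};\Q).\]
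This is the reduced cohomology of the Milnor fibre. It has dimension $(d-1)^p$, and $\mu_d$ acts on it. By the Thom--Sebastiani theorem, the cross product is an isomorphism $\phi(F)\otimes\phi(F')\simeq\phi(F+F')$ for forms in disjoint variables.

Suppose that $p\ge4$ is even, and let $X=\{F=0\}\subset\P^{p-1}$. The affine cone over a topological cycle of middle dimension in $X$ has a class in $H^p_{\{F=0\}}(\C^p)$, hence in $\phi(F)$. By the Gysin and Wang sequences, this identifies $H^{p-2}_\prim(X)$, viewed as a quotient of $H^{p-2}(X)$, with $\phi(F)^{\mu_d}$. The cone over a join is the product of the cones. So joins of cycles correspond to tensor products (compare \cite{sk}).

\begin{lemma}\label{l6}
Write $\phi(F)=\phi(F)^{\mu_d}\oplus\phi'$, with $\phi'$ stable under $\mu_d$. There is a nondegenerate tensor $\beta\in\Lambda^2\phi'$ which is the difference of the classes of two linear subspaces of $\{F(x)+F(x')=0\}$.
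\end{lemma}

\begin{proof}
Let $\zeta=e^{\pi i/d}$, and let $\omega\in\phi(F)^{\otimes2}$ be the class of $\{x'=\zeta x\}$. It is invariant under the diagonal $\mu_d$. We claim that it is nondegenerate. Deforming $F$ to the Fermat form and taking tensor products, we are reduced to $F=x^d$. There the classes of the $d$ lines of $x^d+x'^d=0$ span the diagonal invariants, and are permuted transitively by $1\times\mu_d$. So each has a nonzero component on every nontrivial character, which proves the claim.

The transpose ${}^t\omega$ is the class of $\{x'=\zeta^{-1}x\}$. It equals $(1\otimes\gamma)\omega$ for a generator $\gamma$ of $\mu_d$. Hence $\beta=\omega-{}^t\omega=(1\otimes(1-\gamma))\omega$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}, $(3)\Rightarrow(1)$]
We may assume $p\ge4$ even and $d\ge3$. Put $e=(d-1)^p$, and take $e$ sets of variables $x_1,\dots,x_e\in\A^p$. The symmetric group $\mathfrak S_e$ acts on the smooth hypersurface
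\[Y=\{F(x_1)+\dots+F(x_e)=0\}\subset\P^{pe-1}.\]
The sign component of $\phi(F)^{\otimes e}$ is the line $\Lambda^e\phi(F)$. The Fermat case shows that $\mu_d$ acts trivially on it, since $p$ is even. So $H^*(Y)^\sgn=\Lambda^e\phi(F)$.

1. We show that this line is algebraic. Let $G$ be $F$ plus a general linear form, so that its critical points are nondegenerate. Let $\pi:\sY\to\A^1$ be the family of projective closures $Y_s$ of the hypersurfaces $\sum G(x_i)=s$. They all have $Y$ as hyperplane section at infinity, and $\pi$ has only nondegenerate critical points. A smooth $Y_s$ deforms equivariantly to the closure of $\sum F(x_i)=1$. In the exact sequence
\[0\to H^{pe-2}(Y)^\sgn\to H^{pe-1}_c(Y_s\setminus Y)^\sgn\to H^{pe-1}(Y_s)^\sgn\to0\]
the first two terms are therefore lines. Hence $H^*(Y_s)^\sgn=0$.

By (3) and Kimura's nilpotence theorem \cite{kim}, the generic fibre of $\sG=(\pi_*\1)^\sgn$ is zero. So $\sG$ is supported at finitely many points, and its nearby cycles vanish. Its fibres are then shifts of its vanishing cycles, which are mixed Tate by (B). Thus $h_c(\sY)^\sgn$ is mixed Tate. But $\sY$ is the disjoint union of $\A^{pe}$ and $Y\times\A^1$, so that
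\[h_c(\sY)^\sgn=h(Y)^\sgn\otimes\L.\]
By (C), $h(Y)^\sgn$ is a power of $\L$. Hence $\Lambda^e\phi(F)$ is spanned by an algebraic class $\alpha$.

2. Let $\gamma_1,\dots,\gamma_b$ be a basis of $H^{p-2}_\prim(X)$. Joining $b$ points of $X$ with $(e-b)/2$ copies of the cycle of Lemma \ref{l6} defines an $\mathfrak S_b$-equivariant algebraic correspondence from $X^b$ to $Y$. It sends $\gamma_1\otimes\dots\otimes\gamma_b$ to a class whose sign component is
\[\gamma_1\wedge\dots\wedge\gamma_b\wedge\beta^{(e-b)/2}\ne0.\]
The intersection form of $Y$ is nondegenerate on the sign component. So the transposed correspondence sends $\alpha$ to an alternating algebraic class on $X^b$ which pairs nontrivially with $\gamma_1\otimes\dots\otimes\gamma_b$. Its projection to $H^{p-2}_\prim(X)^{\otimes b}$ is a determinant class.
\end{proof}

\section{The functional equation}
Recall that a motive is \emph{Schur-finite} if some Schur functor kills it.

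\begin{cor}\label{c1}
Assume the equivalent statements of Theorem \ref{t1}. (This is the case if Kahn's conjecture holds over $\C$ modulo homological equivalence.)\\
a) Let $X$ be a smooth hypersurface of dimension $n$ over any field. Then $h(X)$ is finite-dimensional, $Z(X,T)$ is rational over the Grothendieck ring of Chow motives, and
\[Z(X,[\L]^{-n}T^{-1})=[A]\,[\L]^{n\chi(X)/2}(-T)^{\chi(X)}Z(X,T)\]
for an Artin motive $A$ of square $\1$.\\
b) Every geometric motive over a field of characteristic $0$ is Schur-finite. Its zeta function becomes rational under any homomorphism from the Grothendieck ring to a field.
\end{cor}

\begin{proof}
a) A hypersurface is defined over a finitely generated field and lifts to characteristic $0$. Finite dimensionality and the determinant cycle specialise. So $h(X)$ is finite-dimensional, and the invertible Chow motive $\det h(X)$ becomes isomorphic to $\L^{n\chi(X)/2}$ over an algebraic closure. The Galois group acts on the line of morphisms between them by a rational character, which defines $A$. We conclude by \cite[13.3]{andre} and \cite[Th. 1]{kahn}, using $h(X)^*=h(X)\otimes\L^{-n}$ and the evenness of the odd Betti numbers.

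b) The reduction to hypersurfaces is due to Ayoub \cite[\S5]{ayoubC}; we recall it. We may work over $\C$. Schur-finite motives form a thick tensor subcategory \cite{mazza}, so it suffices to treat a smooth projective $X$, by induction on its dimension. Degenerate a smooth hypersurface to one birational to $X$, and take a semistable model. The nearby motive is Schur-finite by (A). Modulo the thick subcategory generated by twists of motives of smaller dimension, it is the sum of the motives of the components of the special fibre. One of these is birational to $X$, which proves the first claim. The second follows because the Hankel determinants of the zeta function are, up to sign, the classes of rectangular Schur functors (compare \cite{mw}).
\end{proof}

\begin{rks}
a) The proof is more precise than the statement. For $n$ even, the determinant classes of very general hypersurfaces of dimension $n$, in infinitely many degrees divisible by $n+2$, suffice for the finite dimensionality of all smooth hypersurfaces of dimensions $n-2$ and $n-3$.\\
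b) For $n$ odd the determinant class is known to be algebraic, but the argument gives nothing. The symplectic group has invariants in every even exterior power, so the analogue of Proposition \ref{p3} is false.
\end{rks}

\begin{thebibliography}{99}
\bibitem{andre} Y. Andr\'e, \emph{Une introduction aux motifs}, Panoramas et Synth\`eses 17, SMF, 2004.
\bibitem{akos} Y. Andr\'e, B. Kahn, \emph{Nilpotence, radicaux et structures mono\"\i dales} (with an appendix by P. O'Sullivan), Rend. Sem. Mat. Univ. Padova 108 (2002).
\bibitem{aoki} K. Aoki, \emph{The weight complex functor is symmetric monoidal}, Adv. Math. 368 (2020).
\bibitem{ayoub6} J. Ayoub, \emph{Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique}, Ast\'erisque 314--315 (2007).
\bibitem{ayoubC} J. Ayoub, \emph{The motivic vanishing cycles and the conservation conjecture}, in Algebraic cycles and motives, vol. 1, LMS Lecture Note Ser. 343, 2007.
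\bibitem{ayoubB} J. Ayoub, \emph{Note sur les op\'erations de Grothendieck et la r\'ealisation de Betti}, J. Inst. Math. Jussieu 9 (2010).
\bibitem{ais} J. Ayoub, F. Ivorra, J. Sebag, \emph{Motives of rigid analytic tubes and nearby motivic sheaves}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).
\bibitem{bbu} G. Baldi, G. Binyamini, D. Urbanik, \emph{Algebraic Hodge generic points are dense}, arXiv:2606.08882.
\bibitem{bat} V. Batyrev, \emph{Variations of the mixed Hodge structure of affine hypersurfaces in algebraic tori}, Duke Math. J. 69 (1993).
\bibitem{beau} A. Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. 1194, Springer, 1986.
\bibitem{bon} M. Bondarko, \emph{Weight structures vs. $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general)}, J. K-Theory 6 (2010).
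\bibitem{bon2} M. Bondarko, \emph{Conservativity of realizations implies that numerical motives are Kimura-finite and motivic zeta functions are rational}, arXiv:1807.10791.
\bibitem{flv} L. Fu, R. Laterveer, C. Vial, \emph{The generalized Franchetta conjecture for some hyper-K\"ahler varieties, II}, J. \'Ec. polytech. Math. 8 (2021).
\bibitem{gkz} I. Gelfand, M. Kapranov, A. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.
\bibitem{gg} R. Gordon, E. Green, \emph{Graded Artin algebras}, J. Algebra 76 (1982).
\bibitem{hpps} C. Haase, A. Paffenholz, L. Piechnik, F. Santos, \emph{Existence of unimodular triangulations -- positive results}, Mem. Amer. Math. Soc. 270 (2021).
\bibitem{kahn} B. Kahn, \emph{Motivic zeta functions of motives}, arXiv:math/0606424, version of June 2006.
\bibitem{kim} S.-I. Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. 331 (2005).
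\bibitem{ll} E. Looijenga, V. Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. 129 (1997).
\bibitem{luna} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).
\bibitem{mazza} C. Mazza, \emph{Schur functors and motives}, K-Theory 33 (2004).
\bibitem{mw} C. Mazza, C. Weibel, \emph{Schur-finiteness in $\lambda$-rings}, arXiv:1011.1444.
\bibitem{oai} OpenAI, \emph{The rational Hodge conjecture for products of K3 surfaces}, preprint, October 2026, github.com/openai/math.
\bibitem{sk} T. Shioda, T. Katsura, \emph{On Fermat varieties}, T\^ohoku Math. J. 31 (1979).
\bibitem{stanley} R. Stanley, \emph{Combinatorics and commutative algebra}, 2nd ed., Birkh\"auser, 1996.
\bibitem{sti} J. Stienstra, \emph{Resonant hypergeometric systems and mirror symmetry}, arXiv:alg-geom/9711002.
\bibitem{voisin} C. Voisin, \emph{The generalized Hodge and Bloch conjectures are equivalent for general complete intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
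\bibitem{voisinH} C. Voisin, \emph{The Hodge conjecture}, in Open problems in mathematics, Springer, 2016.
\end{thebibliography}

\end{document}
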